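\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[all]{xy}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\rg}{\mathrm{R}\Gamma}
\newcommand{\so}{\mathscr{O}}
\newcommand{\oplu}{\widehat{\mathscr{O}}^+}
\newcommand{\sx}{\mathscr{X}}
\newcommand{\sg}{\mathscr{G}}
\newcommand{\scc}{\mathscr{C}}
\newcommand{\sd}{\mathscr{D}}
\newcommand{\se}{\mathscr{E}}
\newcommand{\spp}{\mathscr{P}}
\newcommand{\cG}{\check{G}}
\newcommand{\cX}{\check{X}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\pic}{\mathfrak{pic}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
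\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{On the Brauer group of the $K(n)$-local category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Brauer group of the category of $K(n)$-local spectra is $\Z_p^2\oplus\Z/2(p^n-1)$ for $n\geq 2$, $p\geq 5$ and $2p>n^2$. The main step is an integral computation, valid at all odd primes, of the second cohomology of the Morava stabilizer group with values in the units of the Lubin-Tate ring. It is obtained by moving Kummer classes and bounded differential forms from the Lubin-Tate tower to the Drinfeld tower. We also show that, at odd primes, every $K(n)$-local Azumaya algebra is split by the Lubin-Tate spectrum with residue field $\overline{\F}_p$.
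\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It has been known since the work of Hopkins, Mahowald and Sadofsky \cite{HMS} that the category $\Sp_{K(n)}$ of $K(n)$-local spectra has many invertible objects besides the spheres. At primes that are large compared to the height, their classification amounts to computing the first cohomology of the Morava stabilizer group with values in the units of the Lubin-Tate ring. This computation was carried out at all heights by Barthel, Schlank, Stapleton and Weinstein \cite{BSSW2}, by means of the duality between the Lubin-Tate and Drinfeld towers.

The next invariant is the Brauer group, which classifies $K(n)$-local Azumaya algebras up to Morita equivalence (see \cite{BRS}, \cite{HL}). Hopkins and Lurie \cite{HL} studied the Brauer group of a Lubin-Tate spectrum and found it to be very large. Mor \cite{Mor1}, \cite{Mor2} set up Galois descent for the classes in $\Br(\Sp_{K(n)})$ that are split by a Lubin-Tate spectrum, and determined these classes at height one. In this paper we compute the whole Brauer group at every height $n\geq 2$, for large primes.

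\subsection{The main result}
Let $p$ be an odd prime and let $n\geq 2$. An algebra $B$ in $\Sp_{K(n)}$ is \emph{Azumaya} if it is nonzero and dualizable, and if the map $B\otimes B^{\rm op}\to\End(B)$ is an equivalence. Our main theorem is the following.

\begin{theorem}{\rm (The $K(n)$-local Brauer group)}\label{main}
If $p\geq 5$ and $2p>n^2$, then
$$\Br(\Sp_{K(n)})\simeq \Z_p^2\oplus \Z/2(p^n-1).$$
\end{theorem}

There are two things to prove. First, the Hopkins-Lurie classes must be shown not to contribute. Let $E$ be the Lubin-Tate spectrum of height $n$ with residue field $\overline{\F}_p$. The group $\mu_{p-1}\subset\Z_p^\times$ acts on it through the center of the stabilizer group.

\begin{theorem}{\rm (Splitting)}\label{split}
For every odd $p$, the $K(n)$-local Brauer group of $E^{h\mu_{p-1}}$ is trivial. In particular, every Azumaya algebra in $\Sp_{K(n)}$ is split by $E$.
\end{theorem}

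Second, the descent has to be computed. Set $q=p^n$. Let $A=W(\F_q)[[u_1,\dots,u_{n-1}]]$ be the deformation ring of the Honda formal group of height $n$ over $\F_q$. Let $G=\so_D^\times\rtimes\Gal(\F_q/\F_p)$ be the Morava stabilizer group, where $D$ is the division algebra of invariant $1/n$ over $\Q_p$.

\begin{theorem}{\rm (Cohomology of units)}\label{units}
For every odd $p$ and every $n\geq 2$, we have
$$H^2(G,A^\times)\simeq \Z_p^2\oplus\Z/(p^n-1).$$
\end{theorem}

The bound on $p$ in Theorem \ref{main} is used only to exclude contributions of the higher homotopy groups of $E$ to the descent. We do not determine these contributions for smaller primes, and we do not treat $p=2$.

\subsection{Strategy}
Let $U=1+\mathfrak m$, where $\mathfrak m$ is the maximal ideal of $A$. Theorem \ref{units} reduces to showing that $H^2(G,U)$ is torsion-free of rank $2$. Let $X$ be the generic fiber of $A$, let $\cX$ be the Drinfeld space of dimension $n-1$, and set $\cG=\mathrm{GL}_n(\Z_p)$. By the duality of the towers, the quotients $[X/G]$ and $[\cX/\cG]$ are the same stack $\sx$. Hence the cohomology of a pro-\'etale sheaf on $\sx$ can be computed in two ways. We use this for two kinds of sheaves.

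The sheaf $\mu_p$ controls the torsion. Kummer theory embeds $H^1(G,U/p)$ in $H^2(\sx,\mu_p)$, with codimension at least $2$. The Drinfeld side shows that the latter group has dimension at most $4$. Since $H^1(G,U)$ has rank at least $2$, there is no room for $p$-torsion in $H^2(G,U)$.

The sheaves $\oplu(j)$ control the rank. Up to bounded torsion, the twist by $j$ singles out the bounded $j$-forms on both $X$ and $\cX$. This expresses the rational cohomology of $G$ with values in $\Omega^j_A$ in terms of generalized Steinberg representations. The syntomic complex of weight one then leads from forms to units. At height two there is one extra Hodge class, and we show that it does not come from a class with values in $U$.

Theorem \ref{split} is independent of this geometry. It holds because $\pi_{-2}E^{h\mu_{p-1}}=0$, which forces all the obstructions to the construction of a splitting module to vanish.

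\begin{remark}{\rm (Related work.)}
\begin{enumerate}[leftmargin=*]
\item The use of the two towers in chromatic homotopy theory is due to Barthel, Schlank, Stapleton and Weinstein. The case $j=0$ of Theorem \ref{hodge} is the main computation of \cite{BSSW1}, and we follow their method. The role of the \'etale cohomology of the Drinfeld space in the cohomology of units was found in \cite{BSSW2}, where $H^1(G,A^\times)$ is computed.
\item For analytic (rather than bounded) forms, the comparison of Hodge cohomologies of dual towers is a theorem of Dospinescu and Nizio{\l} \cite{DN}. The device of isolating $\Omega^j$ by a Tate twist of the completed structure sheaf is explained there.
\item The Clifford algebra that appears in the proof of Theorem \ref{split} is the one underlying the theory of Milnor modules of \cite{HL}. The descent formalism in Section \ref{descent} is that of Gepner-Lawson \cite{GL} and Mor \cite{Mor1}.
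\end{enumerate}
\end{remark}

\noindent{\bf Notation and conventions.} Throughout, $p$ is odd, $n\geq 2$, and $d=n-1$. We set $F=W(\F_q)[1/p]$, $k=\overline{\F}_p$ and $C=\widehat{\overline{\Q}}_p$. We write $\sg_L$ for the absolute Galois group of a field $L$, and $\lambda\in H^1(\sg_{\Q_p},\Z_p)$ for the logarithm of the cyclotomic character. We denote by $\Omega^j_A$ the module of continuous $j$-forms of $A$ over $\Z_p$. The groups $A$, $\Omega^j_A$, $U$ carry their profinite topologies.

For a pro-\'etale sheaf $\mathscr F$ on $Y$, we view $\rg(Y,\mathscr F)$ as the condensed complex $S\mapsto\rg(Y\times S,\mathscr F)$. Cohomology of profinite groups is taken in the condensed sense and then evaluated at the point. For profinite or discrete coefficients this is continuous cohomology. A subscript $\Q$ means that $p$ is inverted \emph{after} taking cohomology. An \emph{isogeny} is a map whose kernel and cokernel are killed by a power of $p$. A map of complexes is an isogeny if it induces isogenies on all cohomology groups.

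\section{Preliminaries}

We collect here the facts from $p$-adic geometry that will be used later.

\subsection{The two towers}
The space $X$ is the open unit polydisc of dimension $d$ over $F$, and $G$ acts on it by automorphisms over $\Q_p$. The space $\cX$ is the complement of the rational hyperplanes in $\mathbb P^d_{\Q_p}$. Let $T$ be the diamond of trivializations of the Tate module of the universal formal group over $X$. It carries commuting actions of $G$ and $\cG$, and we have maps
$$\xymatrix@R=14pt{& T\ar[dl]_{\cG}\ar[dr]^{G}\\ X&&\cX,}$$
the right one being the Hodge-Tate period map.

\begin{theorem}{\rm (Faltings, Fargues; see \cite{SW}, \cite{BSSW1})}\label{towers}
The map $T\to X$ is a $G$-equivariant pro-\'etale $\cG$-torsor. The map $T\to\cX$ is a $\cG$-equivariant pro-\'etale $G$-torsor.
\end{theorem}

This is usually stated over $\breve{\Q}_p$, with $\so_D^\times$ in place of $G$. The form above follows, because the period map is defined over $\Q_p$, it is $G$-invariant, and the property of being a torsor can be checked over $\breve{\Q}_p$.

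Let $\mathscr F$ be one of the sheaves $\mu_p$, $\Z_p(j)$, $\oplu(j)$. We set $\rg(\sx,\mathscr F):=\rg(G\times\cG,\rg(T,\mathscr F))$. Pro-\'etale descent gives quasi-isomorphisms
\begin{equation}\label{both}
\rg(G,\rg(X,\mathscr F))\simeq\rg(\sx,\mathscr F)\simeq\rg(\cG,\rg(\cX,\mathscr F)),
\end{equation}
functorial in $\mathscr F$ and compatible with cup products.

\subsection{Cohomology of the Drinfeld space}
For $0\leq j\leq d$, let $P_j\subset\mathrm{GL}_n(\Q_p)$ be a parabolic subgroup with blocks $(n-j,1,\dots,1)$. For a parabolic subgroup $P$, write $Y_P=\mathrm{GL}_n(\Q_p)/P$. Let $\St_j$ be the generalized Steinberg representation: the locally constant $\Z$-valued functions on $Y_{P_j}$, modulo those pulled back from the $Y_P$ with $P\supsetneq P_j$. For $\Lambda=\Z_p,\F_p$, set $\St_j^*(\Lambda)=\Hom(\St_j,\Lambda)$; this is a profinite group. We abbreviate $\St_j^*(\Z_p)$ to $\St_j^*$. Dualizing the resolution of Schneider-Stuhler \cite[\S6]{SS}, we get an exact sequence
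\begin{equation}\label{resol}
0\to\St_j^*(\Lambda)\to M^0\to\cdots\to M^{j-1}\to\Lambda\to0,
\end{equation}
in which each $M^a$ is a finite sum of modules of measures $\Lambda[[Y_P]]$, with $P$ proper. In particular, $\St_1^*(\Lambda)$ is the module of measures of total mass zero on the set $Y_{P_1}$ of rational hyperplanes.

Let $\mathfrak X$ be the standard semistable formal model of $\cX$ over $\Z_p$. We need the following results.

\begin{theorem}\label{drinfeld}
\begin{enumerate}[leftmargin=*]
\item {\rm (Colmez-Dospinescu-Nizio{\l} \cite{CDN2})} For $\Lambda=\Z_p,\F_p$, there are $\cG\times\sg_{\Q_p}$-equivariant isomorphisms
$$\St_j^*(\Lambda)\xrightarrow{\sim}H^j_{\text{\'et}}(\cX_C,\Lambda(j)),$$
where $\sg_{\Q_p}$ acts trivially on the left and $\St_j=0$ for $j>d$. For $j=1$ this is the continuous map sending $\delta_a-\delta_b$ to the Kummer class of $\ell_a/\ell_b$, where $\ell_a$ is an equation of the hyperplane $a$.
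\item {\rm (Grosse-Kl\"onne \cite{GK}, Colmez-Dospinescu-Nizio{\l} \cite{CDN1})} We have $H^a(\mathfrak X,\Omega^j_{\log})=0$ for $a>0$, and there is a $\cG$-equivariant topological isomorphism $H^0(\mathfrak X,\Omega^j_{\log})\simeq\St_j^*$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{cond}
We use claim (1) as a statement about condensed groups only in the following two cases.

The first is $j\leq 1$. The group $H^1(\cX_C,\Lambda(1))$ is a limit of discrete groups, and a continuous bijection from a compact group onto it is a homeomorphism.

The second is the vanishing for $j\geq 2$ when $n=2$. Exhaust $\cX$ by affinoids $V_m\subset\mathbb P^1$. Then $H^2(\cX_C,\mu_p)=\mathrm R^1\lim H^1(V_{m,C},\mu_p)$, and there is nothing in higher degrees. The groups $H^1(V_{m,C},\mu_p)=\so(V_{m,C})^\times/p$ are countable. Hence the vanishing of $\mathrm R^1\lim$ implies the Mittag-Leffler condition, and so the vanishing in the condensed sense. The case of $\Z_p(1)$ follows by d\'evissage and passage to the limit.
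\end{remark}

\subsection{Galois cohomology of $\so_C$}
We will use Tate's computation in the following integral form.

\begin{proposition}{\rm (Tate \cite{Ta})}\label{tate}
Let $L$ be a finite extension of $\Q_p$. The map
$$(1,\lambda):\so_L\oplus\so_L[-1]\to\rg(\sg_L,\so_C)$$
is an isogeny. For $m\neq0$, the complex $\rg(\sg_L,\so_C(m))$ is isogenous to $0$.
\end{proposition}

Tate proves this after inverting $p$. The cones are then exact complexes of Banach spaces, and the open mapping theorem bounds the torsion. Explicit bounds can be found in \cite{BSSW1}.

\section{Representation theoretic computations}

In this short section we compute the cohomology of $\cG$ with values in $\St_j^*$ in low degrees. We use Lazard's theory \cite{Laz} without further comment.

Let $Z=1+p\Z_p$, a central subgroup of both $G$ and $\cG$. Let $\zeta\in H^1(G,\Z_p)$ be the logarithm of the reduced norm, extended by zero on the Galois group, and let $\check\zeta\in H^1(\cG,\Z_p)$ be the logarithm of the determinant. Both restrict nontrivially to $Z\simeq\Z_p$. Hence, by the Leray-Hirsch argument, for a profinite $\Z_p[[G/Z]]$-module $M$ we have
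\begin{equation}\label{center}
(1,\zeta):\ H^i(G/Z,M)_\Q\oplus H^{i-1}(G/Z,M)_\Q\xrightarrow{\sim}H^i(G,M)_\Q,
\end{equation}
and similarly for $\cG$.

\begin{proposition}\label{steinberg}
\begin{enumerate}[leftmargin=*]
\item We have $H^0(\cG,\St_1^*(\F_p))=0$ and $\dim H^1(\cG,\St_1^*(\F_p))=1$.
\item The numbers $h^{i,j}:=\dim H^i(\cG,\St_j^*)_\Q$ are finite, and $h^{i,j}=0$ for $i<j$. Moreover
$$h^{0,0}=h^{1,0}=h^{1,1}=1,\qquad h^{2,0}=0,\qquad h^{2,1}=\begin{cases}1&\text{if }n\geq3,\\2&\text{if }n=2.\end{cases}$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cG_1=1+p\mathrm M_n(\Z_p)$. It is a Poincar\'e duality group of dimension $n^2$, and $\cG$ acts trivially on its dualizing module because the adjoint representation has determinant $1$. Thus $H^i(\cG_1,M)\simeq H_{n^2-i}(\cG_1,M)$, equivariantly for $\cG$, for every profinite $\Z_p[[\cG]]$-module $M$. The group $\cG$ acts transitively on $Y_P$. By Shapiro's lemma,
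\begin{equation}\label{shapiro}
H^i(\cG_1,\Lambda[[Y_P]])\simeq\mathrm{Ind}_{(P\cap\cG)\cG_1}^{\cG}H_{n^2-i}(P\cap\cG_1,\Lambda).
\end{equation}

For the first claim, take $P=P_1$ and $\Lambda=\F_p$. The group $P\cap\cG_1$ is uniform of dimension $n^2-d$, so \eqref{shapiro} vanishes for $i<d$. If $n=2$ and $i=1$, it is induced from the determinant of the adjoint action on $\mathrm{Lie}(P\cap\cG_1)/p$. This character is nontrivial on $\mathrm{diag}(-1,1)$, so the induced representation has no $\cG$-invariants. In all cases we get $H^i(\cG,\F_p[[Y_{P_1}]])=0$ for $i\leq1$. The claim now follows from \eqref{resol}.

For the second claim, invert $p$ in \eqref{shapiro} and take invariants. We find that $H^i(\cG,\Z_p[[Y_P]])_\Q$ is dual to $H^{n^2-i}(P\cap\cG,\Q_p)$, that is, to the cohomology of $\mathrm{Lie}(P)$ in degree $n^2-i$. This is the cohomology of a Levi subalgebra, because the center of the latter has no invariants in the positive exterior powers of the nilradical. The Levi subalgebra has dimension $n^2-2\dim Y_P$. So, for $P$ proper,
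$$H^i(\cG,\Z_p[[Y_P]])_\Q=0\quad\text{for }i<2d.$$
If $n=2$, the group in degree $2$ has dimension $1$. Finally, $H^*(\cG,\Q_p)=H^*(\mathfrak{gl}_n)$ has dimensions $1,1,0$ in degrees $0,1,2$. All the assertions follow from \eqref{resol}.
\end{proof}

\section{Comparison theorems}

We will now express the rational cohomology of $G$ with values in forms through the numbers $h^{i,j}$, and then relate forms to units.

\subsection{Bounded Hodge cohomology}
Let $Y$ be a smooth rigid analytic space over a finite extension $L$ of $\Q_p$. The Hodge-Tate isomorphism $\mathrm R^j\nu_*\widehat{\so}\simeq\Omega^j(-j)$ on $Y_C$ yields a functorial map
$$\mathrm{ht}:H^j(Y,\oplu(j))\to\Omega^j(Y_C)^{\sg_L}=\Omega^j(Y).$$
For $j=1$, it sends the image of the Kummer class of $x\in\so(Y)^\times$ to $\dlog x$.

\begin{proposition}\label{bounded}
Let $j\geq0$. Let $(Y,M)$ be either $(X,\Omega^j_A)$ or $(\cX,H^0(\mathfrak X,\Omega^j_{\log}))$. Then:
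\begin{enumerate}[leftmargin=*]
\item $H^b(Y,\oplu(j))$ is isogenous to $0$ for $b\neq j,j+1$.
\item For $c$ large, $p^c\,\mathrm{ht}$ is an isogeny from $H^j(Y,\oplu(j))$ to $M$.
\item The cup product $\lambda\cup:H^j(Y,\oplu(j))\to H^{j+1}(Y,\oplu(j))$ is an isogeny.
\end{enumerate}
\end{proposition}

\begin{proof}
($\bullet$) \emph{Affinoids.} We first prove the analogous statements, with uniform bounds, for two families of affinoids $V$ equipped with lattices $\Lambda^i_V\subset\Omega^i(V)$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Over $L=\Q_p$: the generic fibers of the affine opens $\mathfrak V\subset\mathfrak X$, with $\Lambda^i_V=\Omega^i_{\log}(\mathfrak V)$.
\item Over $L=F$: the closed polydiscs $X_r\subset X$ of radius $r=p^{-1/\ell}$, where $\ell$ is an integer prime to $p$. Here $\Lambda^i_V$ consists of the forms $\sum a_{\alpha,I}u^\alpha du_I$ on $X_r$ with $|a_{\alpha,I}|r^{|\alpha|}\leq1$.
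\end{enumerate}
In both cases $V_C$ has a natural affine formal model $\mathfrak V_C$ over $\so_C$, semistable in case (a) and smooth in case (b). Each of the lattices $\Lambda^i_V\widehat\otimes_{\so_L}\so_C$ and $\Omega^i_{\log}(\mathfrak V_C)$ contains $p^{d+1}$ times the other.

By the integral Hodge-Tate comparison theorem (\cite[Th.~8.3]{BMS} in the smooth case, \cite[Th.~4.11]{CK} in the semistable case), the quotient of $\mathrm R^i\nu_*\oplu$ on $\mathfrak V_C$ by its $(\zeta_p-1)$-torsion is the Breuil-Kisin twist $\Omega^i_{\log}\{-i\}$. This identification agrees with the rational one up to a power of $\zeta_p-1$ depending only on $i$. It follows that we have $\sg_L$-equivariant isogenies
$$H^i(V_C,\oplu(j))\to\Lambda^i_V\widehat\otimes_{\so_L}\so_C(j-i),$$
with bounds independent of $V$.

The lattice $\Lambda^i_V$ is a completed direct sum of copies of $\so_L$. Hence the Galois cohomology of the right-hand side is computed by $\Lambda^i_V\widehat\otimes_{\so_L}\rg(\sg_L,\so_C(j-i))$. By Proposition \ref{tate}, up to isogeny, only the terms with $i=j$ and Galois degree $0$ or $1$ remain in the Hochschild-Serre spectral sequence. They are $\Lambda^j_V$ and $\lambda\Lambda^j_V$. This proves (1), (2), (3) for $(V,\Lambda^j_V)$, with bounds independent of $V$. The complexes involved are $p$-complete and their condensed structure is the $p$-adic one, so the statements hold for condensed groups.

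($\bullet$) \emph{The Lubin-Tate space.} We have $\rg(X,\oplu(j))=\mathrm R\lim_r\rg(X_r,\oplu(j))$. The maps in (2) and (3) are compatible with restrictions and the bounds are uniform. It is thus enough to show that $\mathrm R\lim_r\Lambda^j_{X_r}=\Omega^j_A$. For $r<r'$, the restriction $\Lambda^j_{X_{r'}}\to\Lambda^j_{X_r}$ factors through the profinite group of all formal series with $|a_{\alpha,I}|r'^{|\alpha|}\leq1$. So our system is pro-isomorphic to a system of profinite groups. Its $\mathrm R^1\lim$ vanishes and its limit is $\Omega^j_A$.

($\bullet$) \emph{The Drinfeld space.} Choose a countable affine covering of the separated formal scheme $\mathfrak X$. Again by uniformity, it is enough to show that the \v Cech complex of $\Omega^j_{\log}$ is a resolution of $M$ in condensed groups. It is a resolution of abstract groups by Theorem \ref{drinfeld}(2). Its terms are Polish groups, so it is strictly exact by the open mapping theorem. A surjection of Polish groups remains surjective on continuous maps from a profinite set, and we are done.
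\end{proof}

\begin{theorem}{\rm (Bounded Hodge cohomology)}\label{hodge}
For all $i,j\geq0$, we have $\dim H^i(G,\Omega^j_A)_\Q=h^{i,j}$. Moreover, the map $\mathrm{ht}$ induces a decomposition
\begin{equation}\label{decomp}
H^{i+j}(\sx,\oplu(j))_\Q\simeq H^i(G,\Omega^j_A)_\Q\oplus\lambda\cup H^{i-1}(G,\Omega^j_A)_\Q.
\end{equation}
\end{theorem}

\begin{proof}
Set $N=\tau_{\leq j}\rg(X,\oplu(j))$. By Proposition \ref{bounded}, we have isogenies
$$N\to\Omega^j_A[-j],\qquad(1,\lambda):N\oplus N[-1]\to\rg(X,\oplu(j)).$$
They are $G$-equivariant by functoriality. Applying $\rg(G,-)$, inverting $p$ and using \eqref{both}, we get \eqref{decomp}.

The same argument for $\cX$, together with Theorem \ref{drinfeld}(2), shows that the left-hand side of \eqref{decomp} has dimension $h^{i,j}+h^{i-1,j}$. The first claim follows by induction on $i$.
\end{proof}

\subsection{From forms to units}

\begin{proposition}\label{syntomic}
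There is a fiber sequence
$$\rg(G,U)[-1]\xrightarrow{\dlog}\rg(G,\Omega_A^{\geq1})\to\rg(G,\Omega_A^\bullet).$$
\end{proposition}

\begin{proof}
Let $R$ be a $p$-complete, $p$-torsion-free ring such that $R/p$ has a finite $p$-basis. Its $p$-completed de Rham complex computes the crystalline cohomology of $R/p$. Recall (see \cite{Kato} and, for functoriality in the derived $\infty$-category, \cite[\S6]{AMMN}) that there are a functorial complex
$$\mathrm{Syn}(R)=\mathrm{fib}\big(1-\tfrac{\varphi}{p}:\Omega_R^{\geq1}\to\Omega_R^\bullet\big)$$
and a functorial symbol map $R^\times\to H^1\mathrm{Syn}(R)$. A lift $\varphi$ of Frobenius to $R$ can be used to represent $\mathrm{Syn}(R)$. The symbol of $x$ is then $(\dlog x,\frac1p\log(x^p/\varphi(x)))$.

We apply this to the cosimplicial ring of continuous cochains
$$R^s=\mathscr C(G^s,A)=W(P^s)[[u_1,\dots,u_d]],\qquad P^s=\mathscr C(G^s,\F_q).$$
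The ring $P^s$ is perfect, so the $u_i$ form a $p$-basis and $\Omega^j_{R^s}=\mathscr C(G^s,\Omega^j_A)$. Take the lift with $\varphi(u_i)=u_i^p$. For $j\geq1$, the operator $\varphi/p$ is $(u)$-adically topologically nilpotent on $\Omega^j_{R^s}$, so $1-\varphi/p$ is bijective there. Hence $\mathrm{Syn}(R^s)\simeq R^s[-1]$, and the symbol map becomes
$$\mathscr C(G^s,U)=1+(p,u)R^s\to R^s,\qquad x\mapsto\tfrac1p\log(x^p/\varphi(x)).$$

This map is bijective. Indeed, on $1+pW(P^s)$ it sends $\exp(py)$ to $py-\varphi(y)$, which gives a bijection onto $W(P^s)$. On $1+(u)R^s$ it respects the $(u)$-adic filtrations and induces the identity on the graded pieces.

The cosimplicial complex $\mathrm{Syn}(R^\bullet)$ is thus concentrated in degree $1$, where the symbol map identifies it with the cosimplicial group $\mathscr C(G^\bullet,U)$. We conclude by taking totalizations.
\end{proof}

\section{Cohomology of units}

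In this section we prove Theorem \ref{units}. We have a $G$-equivariant decomposition $A^\times=\F_q^\times\times U$. Since $p$ is odd, $U$ is a torsion-free pro-$p$ group. The cohomology of $G$ with finite coefficients is finite, so the groups $H^i(G,U)$ are pro-$p$ as well.

\begin{lemma}\label{two}
The $\Z_p$-module $H^1(G,U)$ has rank at least $2$.
\end{lemma}

\begin{proof}
This is part of \cite{BSSW2}; we recall the argument. Consider the classes in $H^1(G,A^\times)$ of the reduced norm and of the Lie algebra of the universal formal group. The Lubin-Tate formal $\so_F$-module lifts the Honda group, and gives a map $A\to\so_F$ invariant under $\so_F^\times\subset\so_D^\times$. Under this map the two classes restrict, up to sign, to the norm and to the identity character of $\so_F^\times$. Since $n\geq2$, the logarithms of these characters are linearly independent.
\end{proof}

\subsection{Torsion}

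\begin{lemma}\label{kummer}
There is an exact sequence
$$0\to H^1(G,\F_p)\oplus H^1(G,U/p)\to H^2(\sx,\mu_p)$$
whose image restricts to zero in $H^2(X,\mu_p)$.
\end{lemma}

\begin{proof}
A unit on $X$ has constant absolute value. Thus $\so(X)^\times=p^\Z\times A^\times$, and $\so(X)^\times/p=\F_p\oplus U/p$ as a profinite $G$-module. The Kummer map
$$\iota:\F_p\oplus U/p\to H^1(X,\mu_p)$$
is injective on points. Its source being profinite, it is an injection of condensed groups.

The cokernel of $\iota$ on points is $\Pic(X)[p]$, and we claim that it vanishes. The polydisc $X_r$, $r=p^{-1/\ell}$, becomes a unit polydisc over an extension of degree $\ell$. So $\Pic(X_r)$ is killed by $\ell$, which is prime to $p$. Hence $\Pic(X)[p]$ is contained in $\mathrm R^1\lim_r\so(X_r)^\times$. Now $\so(X_r)^\times$ is the product of $F^\times$ and of the group of units with constant term $1$. The latter groups form a system that is pro-isomorphic to a system of compact groups. So $\mathrm R^1\lim$ vanishes, as claimed.

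It follows that $H^0(G,\mathrm{coker}\,\iota)=0$, so $H^1(G,\iota)$ is injective. Finally, $H^0(X,\mu_p)=0$, and the spectral sequence attached to \eqref{both} identifies $H^1(G,H^1(X,\mu_p))$ with the kernel of $H^2(\sx,\mu_p)\to H^2(X,\mu_p)$.
\end{proof}

\begin{proposition}\label{torsion}
The group $H^2(G,U)$ is torsion-free.
\end{proposition}

\begin{proof}
We estimate the dimension of $H^2(\sx,\mu_p)$ on both sides of the tower.

($\bullet$) \emph{The Drinfeld side.} Set $\Pi=\cG\times\sg_{\Q_p}$. By \eqref{both} and Galois descent, there is a spectral sequence
$$E_2^{a,b}=H^a(\Pi,H^b(\cX_C,\mu_p))\Rightarrow H^{a+b}(\sx,\mu_p).$$
We bound its terms using Theorem \ref{drinfeld}(1) and Remark \ref{cond}.

The groups $H^i(\sg_{\Q_p},\mu_p)$ have dimensions $0,2,1$ for $i=0,1,2$. The abelianization of $\cG$ is $\Z_p^\times$, so $H^1(\cG,\F_p)$ has dimension $1$. By the K\"unneth formula, $\dim E_2^{2,0}=3$.

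By Proposition \ref{steinberg}(1) and inflation-restriction, $E_2^{1,1}$ embeds in the line $H^1(\cG,\St_1^*(\F_p))$.

The term $E_2^{0,2}$ vanishes, because $\sg_{\Q_p}$ acts on $H^2(\cX_C,\mu_p)$ through the inverse of the mod $p$ cyclotomic character. Hence $\dim H^2(\sx,\mu_p)\leq4$.

($\bullet$) \emph{The Lubin-Tate side.} We claim that $H^1(G,U/p)$ has codimension at least $2$ in $H^2(\sx,\mu_p)$. The reduced norm gives a nonzero class in $H^1(G,\F_p)$. If $p$ divides $n$, the quotient $\Gal(\F_q/\F_p)$ gives a second, independent class, and the claim follows from Lemma \ref{kummer}. If $p$ does not divide $n$, a nonzero element of $H^2(\sg_{\Q_p},\mu_p)$ remains nonzero over $F$, hence on $X$, since $X(F)\neq\emptyset$. Its pullback to $\sx$ is thus outside the subspace described in Lemma \ref{kummer}, and the claim follows again.

We conclude that $\dim H^1(G,U/p)\leq2$. In the exact sequence
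$$0\to H^1(G,U)/p\to H^1(G,U/p)\to H^2(G,U)[p]\to0,$$
the first term has dimension at least $2$ by Lemma \ref{two}. So the last one vanishes.
\end{proof}

\subsection{Rank}

\begin{proposition}\label{rank}
The map $\dlog:H^1(G,U)_\Q\to H^1(G,\Omega^1_A)_\Q$ is surjective. The map
$$\dlog:H^2(G,U)_\Q\to H^2(G,\Omega^1_A)_\Q$$
is nonzero and its kernel has dimension $1$.
\end{proposition}

\begin{proof}
Set $H^m_{\rm dR}=H^m(G,\Omega_A^\bullet)_\Q$ and $H^m_+=H^m(G,\Omega_A^{\geq1})_\Q$. By Theorem \ref{hodge} and Proposition \ref{steinberg}(2), we have $H^i(G,\Omega^j_A)_\Q=0$ for $i<j$. Therefore
\begin{equation}\label{inj}
H^1_+=0,\qquad H^2_+\hookrightarrow H^1(G,\Omega^1_A)_\Q,\qquad H^3_+\hookrightarrow H^2(G,\Omega^1_A)_\Q.
\end{equation}
Since $h^{2,0}=0$, the Hodge filtration yields an exact sequence
\begin{equation}\label{hodgeseq}
0\to H^1_{\rm dR}\to H^1(G,A)_\Q\to H^2_+\to H^2_{\rm dR}\to0.
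\end{equation}
In particular, $H^1_{\rm dR}$ and $H^2_+$ have dimension at most $1$.

On the other hand, Proposition \ref{syntomic} gives an exact sequence
\begin{equation}\label{synseq}
0\to H^1_{\rm dR}\to H^1(G,U)_\Q\to H^2_+\to H^2_{\rm dR}\to H^2(G,U)_\Q\to H^3_+.
\end{equation}
By Lemma \ref{two}, both $H^1_{\rm dR}$ and $H^2_+$ have dimension exactly $1$, and $H^1(G,U)_\Q\to H^2_+$ is surjective. This proves the first claim, because $h^{1,1}=1$. Moreover, \eqref{hodgeseq} now shows that $\dim H^2_{\rm dR}=1$. By \eqref{synseq} and \eqref{inj}, this line is the kernel of $\dlog$ in degree $2$.

Finally, choose $x\in H^1(G,U)_\Q$ with $\dlog x\neq0$. The group $Z$ acts trivially on $A$, and $h^{0,1}=0$. By \eqref{center}, the class $\dlog x$ is inflated from $G/Z$, and $\dlog(\zeta\cup x)=\zeta\cup\dlog x$ is nonzero.
\end{proof}

For $n\geq3$ we have $h^{2,1}=1$, so $H^2(G,U)$ has rank $2$.

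\subsubsection{Height two}
For $n=2$ we have $h^{2,1}=2$, and it remains to show that $\dlog$ is not surjective in degree $2$. This will follow from a property of the \'etale cohomology of $\sx$.

\begin{lemma}\label{decomposable}
Let $n=2$. Then $H^3(\sx,\Z_p(1))_\Q$ is spanned by the cup products of classes in $H^1(\sx,\Z_p)$ with classes in $H^2(\sx,\Z_p(1))$.
\end{lemma}

\begin{proof}
Set $M=H^1(\cX,\Z_p(1))$, $N=H^2(\cX,\Z_p(1))$ and $V=H^1(\sg_{\Q_p},\Z_p(1))$. The units $\ell_a/\ell_b$ are defined over $\Q_p$, and their classes generate $\St_1^*$ topologically. So Theorem \ref{drinfeld}(1), Remark \ref{cond} and Galois descent give exact sequences of profinite $\cG/Z$-modules
\begin{gather*}
0\to V\to M\to\St_1^*\to0,\\
0\to H^2(\sg_{\Q_p},\Z_p(1))\to N\to H^1(\sg_{\Q_p},\Z_p)\otimes\St_1^*\to0.
\end{gather*}
The other groups $H^b(\cX,\Z_p(1))$ vanish, because $H^0(\sg_{\Q_p},\Z_p(1))=H^2(\sg_{\Q_p},\Z_p)=0$. Hence $H^1(\cG,M)\subset H^2(\sx,\Z_p(1))$, and we have an exact sequence
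\begin{equation}\label{three}
H^2(\cG,M)\to H^3(\sx,\Z_p(1))\to H^1(\cG,N).
\end{equation}

Set $H=\cG/Z$. Its Lie algebra is $\mathfrak{sl}_2$, so $H^i(H,V)_\Q=0$ for $i=1,2$. By \eqref{center} and Proposition \ref{steinberg}(2), the space $H^i(H,\St_1^*)_\Q$ has dimension $1$ for $i=1,2$. Thus $H^1(H,M)_\Q$ is spanned by one class $c$, whose image generates $H^1(\cG,\St_1^*)_\Q$.

We claim that $H^2(H,M)_\Q=0$. We have an exact sequence
$$0\to H^2(H,M)_\Q\to H^2(H,\St_1^*)_\Q\to H^3(H,V)_\Q\to H^3(H,M)_\Q,$$
so it suffices to show that the last map is not injective. By Poincar\'e duality, it is the map $V_\Q\to(M_H)_\Q$ to the coinvariants. Let $z$ be the standard coordinate on $\cX\subset\mathbb A^1$. It is a unit, and a diagonal matrix in $\cG$ sends it to $(1+p)z$. So the Kummer class of $1+p$, which is nonzero in $V_\Q$, vanishes in $M_H$. This proves the claim.

By \eqref{center}, the space $H^2(\cG,M)_\Q$ is therefore spanned by $\check\zeta\cup c$. By the description of $N$, the space $H^1(\cG,N)_\Q$ is spanned by the images of the classes $\check\zeta\cup b$ and $a\cup c$, for $b\in H^2(\sg_{\Q_p},\Z_p(1))$ and $a\in H^1(\sg_{\Q_p},\Z_p)$. We conclude by \eqref{three}.
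\end{proof}

\begin{corollary}\label{propart}
For all $n\geq2$, we have $H^2(G,U)\simeq\Z_p^2$.
\end{corollary}

\begin{proof}
A torsion-free abelian pro-$p$ group is a product of copies of $\Z_p$. By Propositions \ref{torsion} and \ref{rank}, we only need to show that, for $n=2$, the map $\dlog$ is not surjective in degree $2$.

Assume that it is. The Kummer map $U[-1]\to\rg(X,\Z_p(1))$ is $G$-equivariant, and its composite with $\mathrm{ht}$ is $\dlog$. So \eqref{decomp} and the first claim of Proposition \ref{rank} show that
$$H^3(\sx,\Z_p(1))_\Q\to H^3(\sx,\oplu(1))_\Q$$
is surjective. The target has dimension $h^{2,1}+h^{1,1}=3$. But, by Lemma \ref{decomposable}, the image is contained in the span of the products of $H^1(\sx,\oplu)_\Q$ and $H^2(\sx,\oplu(1))_\Q$. By \eqref{decomp} these spaces have dimensions $2$ and $1$, so the image has dimension at most $2$. This is a contradiction.
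\end{proof}

\subsection{Proof of Theorem \ref{units}}\label{big}
It will be convenient, here and below, to pass to the residue field $k=\overline{\F}_p$. Set $\GG=\so_D^\times\rtimes\widehat\Z$ and $\breve A=W(k)[[u_1,\dots,u_d]]$, and let $\breve U$ be the group of principal units of $\breve A$. The kernel of $\GG\to G$ is $\Gal(k/\F_q)$. It has no higher cohomology with values in $k$ or in $k^\times$. Filtering by the powers of the maximal ideal, we obtain
$$H^i(\GG,\breve U)\simeq H^i(G,U),\qquad H^i(\GG,k^\times)\simeq H^i(G,\F_q^\times).$$

The kernel of $\so_D^\times\to\F_q^\times$ is pro-$p$, so $H^i(\so_D^\times,k^\times)=H^i(\F_q^\times,k^\times)$. This group vanishes for $i=2$. For $i=1$ it is cyclic of order $q-1$, generated by the inclusion $\F_q^\times\subset k^\times$, which is fixed by $\widehat\Z$. Hence
$$H^2(\GG,k^\times)=H^1(\widehat\Z,\Z/(q-1))=\Z/(q-1).$$
Together with Corollary \ref{propart}, this proves Theorem \ref{units}. \qed

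\section{The Brauer group}

We pass now to homotopy theory. Set $\scc=\Sp_{K(n)}$. Tensor products and module categories are taken in $\scc$. We have $\pi_*E=\breve A[u^{\pm1}]$ with $|u|=2$, and $\GG$ acts on $E$.

An algebra $B$ in $\scc$ is Azumaya if and only if $\Mod_B$ is invertible among presentable $\scc$-linear categories. Morita equivalence amounts to equivalence of these categories. The same holds over any commutative algebra in $\scc$ (see \cite[\S2]{HL}).

\subsection{Splitting of Azumaya algebras}
Set $R=E^{h\mu_{p-1}}$. An element $a\in\mu_{p-1}$ acts on $\pi_{2t}E$ by $a^t$, so $\pi_*R=\breve A[v^{\pm1}]$ with $|v|=2p-2$. Let $\kappa=R/(p,u_1,\dots,u_d)$. It is a finite $R$-module with homotopy $\kappa_*=k[v^{\pm1}]$. The property that matters is
\begin{equation}\label{gap}
\kappa_{-2}=0.
\end{equation}

By Strickland \cite{Str}, $\kappa$ has a homotopy associative and commutative product over $R$. Moreover, $\pi_*\End_R(\kappa)$ is an exterior algebra over $\kappa_*$ on derivations $Q_1,\dots,Q_n$ of degree $-1$. The functor $\kappa_*(-)=\pi_*(\kappa\otimes_R-)$ is thus symmetric monoidal, with values in graded $\kappa_*$-modules with the Koszul sign rule. It detects equivalences of $K(n)$-local $R$-modules. Such a module $P$ is dualizable if and only if $\kappa_*(P)$ has finite rank (see \cite[\S8]{HS}).

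\begin{lemma}\label{clifford}
Let $B$ be an Azumaya algebra over $R$, and set $\se=\End_R(\kappa)\otimes_RB$. There is a nonzero graded $\kappa_*$-module $V$ of finite rank such that
$$\kappa_*(B)\simeq\End(V),\qquad\pi_*\se\simeq\End(V)\otimes_{\kappa_*}\Lambda,$$
where $\Lambda$ is an exterior algebra over $\kappa_*$ on $n$ generators of degree $-1$.
\end{lemma}

\begin{proof}
Set $\bar B=\kappa_*(B)$. It is nonzero of finite rank, and $\bar B\otimes\bar B^{\rm op}\simeq\End(\bar B)$. Hence $\bar B$ is graded simple, and its central elements of even degree lie in $\kappa_*$. By the graded Wedderburn theorem, it is a graded matrix algebra over a graded division algebra $\Delta$. Since $k$ is algebraically closed, $\Delta=k[w^{\pm1}]$ for some homogeneous $w$. If $|w|$ were odd, then $w^2\in\kappa_*$, and the even number $p-1$ would divide $|w|$. So $|w|$ is even, $w\in\kappa_*$, and $\bar B\simeq\End(V)$.

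Left multiplication $\kappa\to\End_R(\kappa)$ makes $\End_R(\kappa)$ a free left $\kappa$-module on the monomials $Q^I$, in the homotopy category. Therefore $\pi_*\se=\bigoplus_I\bar BQ^I$. Since the $Q_i$ are derivations, the graded commutators satisfy
$$[Q_i,b]=Q_i(b)\quad(b\in\bar B),\qquad[Q_i,Q_j]=0.$$
Graded derivations of $\End(V)$ are inner, so $Q_i(b)=[a_i,b]$ for some $a_i\in\bar B$ of degree $-1$.

Set $q_i=Q_i-a_i$. These elements lie in the graded commutant of $\bar B$, and the monomials $q^I$ again form a basis of $\pi_*\se$ over $\bar B$. The relations above show that $[q_i,q_j]\in\bar B$. Being in the commutant of $\bar B$, this element is a scalar of degree $-2$, hence zero by \eqref{gap}. As $p$ is odd, the $q_i$ generate an exterior algebra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
We keep the notation of Lemma \ref{clifford}, and view $V$ as a $\pi_*\se$-module on which the $q_i$ act by zero. We will realize it as the homotopy of an $\se$-module.

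Tensoring the Koszul resolution of $\kappa_*$ over $\Lambda$ with $V$ gives a projective resolution $F_\bullet\to V$, in which $F_s$ is a sum of copies of $\Sigma^{-s}(V\otimes\Lambda)$. Let $K_s$ be the kernel of $F_s\to F_{s-1}$. Degree zero maps $\Sigma^{-2}(V\otimes\Lambda)\to V$ are given by elements of $\kappa_{-2}$. Hence $\Hom(\Sigma^sF_{s+2},V)=0$, and so
\begin{equation}\label{ext}
\mathrm{Ext}^1_{\pi_*\se}(\Sigma^sK_s,V)=0,\qquad s\geq1.
\end{equation}

Projective modules, and maps out of them, can be realized. Let $N_1$ be the cofiber of a realization of $F_1\to F_0$. For $s=1$, we then have an exact sequence
$$0\to V\to\pi_*N_s\to\Sigma^sK_s\to0.$$
Assume that $N_s$ has been constructed with this property. The sequence splits by \eqref{ext}. Realize the resulting map $\Sigma^sF_{s+1}\to\Sigma^sK_s\to\pi_*N_s$, and let $N_{s+1}$ be its cofiber. Then $N_{s+1}$ has the same property, and $\pi_*N_s\to\pi_*N_{s+1}$ is the identity on $V$ and kills the complementary summand. So $N=\mathrm{colim}_sN_s$ satisfies $\pi_*N\simeq V$.

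The module $\kappa^\vee\otimes_RB$ is a compact generator of $\Mod_B$. By Morita theory, $P\mapsto\kappa\otimes_RP$ is an equivalence from $\Mod_B$ to $\se$-modules. Thus there is a $B$-module $P$ with $\kappa_*(P)\simeq V$ as a $\kappa_*(B)$-module. It is nonzero and dualizable over $R$. The action map $B\to\End_R(P)$ induces the identity of $\End(V)$ on $\kappa_*(-)$, so it is an equivalence. Hence $B$ is Morita trivial.
\end{proof}

\subsection{Descent}\label{descent}
Let $E^\bullet=E^{\otimes(\bullet+1)}$ be the Amitsur complex of $E$ in $\scc$. Recall (see \cite{DH}) that $E^s$ is the spectrum of continuous functions on $\GG^s$ with values in $E$, and that $\pi_tE^\bullet$ is the complex of continuous cochains of $\GG$ with values in $\pi_tE$. Let $\pic^\bullet$ be the cosimplicial Picard spectrum of $\Mod_{E^\bullet}$.

\begin{proposition}\label{tot}
For every odd $p$, we have $\Br(\scc)\simeq\pi_{-1}\Tot\pic^\bullet$.
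\end{proposition}

\begin{proof}
($\bullet$) \emph{Descent of categories.} The algebra $E$ is descendable in $\scc$. For the residue field $\F_q$ this follows from the theorem of Hopkins-Ravenel (see \cite[\S10]{Mat}). It remains true over $k$, because the unit is the fiber of $\varphi-1$ on its maximal unramified extension.

It follows that presentable $\scc$-linear categories satisfy descent along $E$ (see \cite[\S3]{Mat}). The component of the unit in the space of invertible $\Mod_{E^s}$-linear categories is $\Omega^\infty\Sigma\pic^s$. Therefore $\pi_{-1}\Tot\pic^\bullet$ is the group of invertible $\scc$-linear categories $\sd$ such that $\Mod_E(\sd)\simeq\Mod_E$. By Theorem \ref{split}, it contains $\Br(\scc)$. It remains to show that every such $\sd$ is a category of modules.

($\bullet$) \emph{Existence of a compact object.} Recall that $\scc$ is compactly generated and is an idempotent algebra in presentable stable categories \cite{CSY}. In particular, colimit-preserving functors between $\scc$-linear categories are automatically linear. Since $\sd$ is invertible over $\scc$, it is dualizable as a presentable stable category.

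By \cite{DH} and \cite{Rog}, $E$ is the filtered colimit of the dualizable algebras $E^{hN}$, for $N\subset\GG$ open and normal. So $\Mod_E(\sd)$ is the filtered colimit of the dualizable categories $\Mod_{E^{hN}}(\sd)$, along functors whose right adjoints preserve colimits. Passing to compact objects commutes with such colimits (Efimov \cite[\S1]{Ef}). Since $\Mod_E$ has nonzero compact objects, so does $\Mod_{E^{hN}}(\sd)$ for some $N$. The forgetful functor from this category to $\sd$ is conservative, and it preserves compact objects because $E^{hN}$ is dualizable. Thus $\sd$ contains a nonzero compact object $Y$.

($\bullet$) \emph{Generation.} The functor $-\otimes Y:\scc\to\sd$ takes finite spectra of type $n$, which are compact generators of $\scc$, to compact objects. So its right adjoint preserves colimits and is $\scc$-linear. Let $B\in\scc$ be the endomorphism algebra of $Y$. We get a fully faithful functor $\Mod_B\to\sd$ with a linear, colimit-preserving right adjoint.

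Such a functor remains fully faithful after tensoring with $\sd^{-1}$. Its image is then a nonzero localizing subcategory of $\scc$, hence all of $\scc$ by \cite[Th.~7.5]{HS}. So $\sd\simeq\Mod_B$, and $B$ is Azumaya.
\end{proof}

\begin{lemma}\label{pic}
Every invertible $E^s$-module is, locally on $\GG^s$, equivalent to $E^s$ or $\Sigma E^s$. Hence $\pi_t\pic^\bullet$ is the complex of continuous cochains of $\GG$ with values in $\Z/2$ for $t=0$, in $\breve A^\times$ for $t=1$, and in $\pi_{t-1}E$ for $t\geq2$.
\end{lemma}

\begin{proof}
(Compare \cite{Mor1}.) Only the first claim needs a proof. Let $L$ be an invertible $E^s$-module, and give $K=E/(p,u_1,\dots,u_d)$ the structure of an associative $E$-algebra. Then $K\otimes_EL$ is a compact module over $K\otimes_EE^s$. This algebra is the filtered colimit of the products $K^S$, over the finite quotients $S$ of $\GG^s$. So the module comes from a finite stage, and it is a sum of shifts of free modules, locally on $\GG^s$. Restriction to points shows that its rank is $1$.

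After localizing and shifting, we may assume that $\pi_*(K\otimes_EL)$ is free on a generator of degree $0$. By descending induction and completeness, all the quotients $L/(p,u_1,\dots,u_i)$, and $L$ itself, have even homotopy. So the generator lifts to $\pi_0L$. The resulting map $E^s\to L$ is an equivalence after tensoring with $K$, hence an equivalence.
\end{proof}

\subsection{The part prime to $p$}
Let $\spp$ be the Picard groupoid of invertible graded $k[u^{\pm1}]$-modules, with the Koszul sign rule. We view it as a spectrum with $\pi_0=\Z/2$ and $\pi_1=k^\times$. The group $\GG$ acts on it, through $\F_q^\times\rtimes\widehat\Z$, and $\F_q^\times$ acts on $u$ by a character that generates $\Hom(\F_q^\times,k^\times)$.

\begin{lemma}\label{finite}
The group $\pi_{-1}\spp^{h\GG}$ is cyclic of order $2(q-1)$.
\end{lemma}

\begin{proof}
Write $\Phi=\F_q^\times$. The homotopy groups of $\spp$ are torsion of order prime to $p$, so we may replace $\GG$ by $\Phi\rtimes\widehat\Z$.

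The group $\pi_0\spp^{h\Phi}$ of equivariant graded lines is an extension of $\Z/2$ by $\Hom(\Phi,k^\times)$. Let $\sigma$ be the shift of the unit. It is odd, and $2\sigma$ generates $\Hom(\Phi,k^\times)$. So $\pi_0\spp^{h\Phi}$ is cyclic of order $2(q-1)$, generated by $\sigma$. The action of $\widehat\Z$ on it is trivial, since $\sigma$ is equivariant for the whole group.

We claim that $\pi_{-1}\spp^{h\Phi}=0$. As a pointed set, this is $\pi_0(\mathrm B\spp)^{h\Phi}$, so it depends only on the monoidal groupoid underlying $\spp$. The latter is $\Phi$-equivariantly equivalent to the groupoid attached to the complex
$$k^\times u^\Z\xrightarrow{\deg}\Z.$$
No signs intervene here, because all homogeneous units have even degree. Since $H^2(\Phi,k^\times)=0$, it is enough to show that the composite of the connecting maps
$$H^1(\Phi,\Z/2)\to H^2(\Phi,2\Z)\to H^3(\Phi,k^\times)$$
is injective. The first map is injective because $H^1(\Phi,\Z)=0$. The second is the cup product with a generator of $H^1(\Phi,k^\times)$, so it is bijective by the periodicity of the cohomology of the cyclic group $\Phi$. This proves the claim.

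The Hochschild-Serre spectral sequence now gives $\pi_{-1}\spp^{h\GG}=H^1(\widehat\Z,\pi_0\spp^{h\Phi})=\Z/2(q-1)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Assume that $p\geq5$ and $2p>n^2$. Then $p-1>n$, so $\so_D^\times$ has no $p$-torsion and its $p$-cohomological dimension is $n^2$. By Galois descent for $W(k)$-modules, $H^s(\GG,\pi_mE)=0$ for $s>n^2$. The action of $\mu_{p-1}$ shows that these groups also vanish unless $2p-2$ divides $m$.

By Lemma \ref{pic}, the groups contributing to $\pi_{-1}$ and $\pi_{-2}$ of $\Tot\tau_{\geq2}\pic^\bullet$ are the $H^s(\GG,\pi_{t-1}E)$ with $t\geq2$ and $s\geq t+1$. If such a group is nonzero, then $t-1\geq2p-2$, so $s\geq2p>n^2$, which is impossible. Hence, by Proposition \ref{tot},
$$\Br(\scc)\simeq\pi_{-1}\Tot\tau_{\leq1}\pic^\bullet.$$

By Lemma \ref{pic} again, the functor $L\mapsto\pi_*L\otimes_{\breve A}k$ is symmetric monoidal on invertible modules. It induces a map from $\tau_{\leq1}\pic^\bullet$ to the continuous cochains of $\GG$ with values in $\spp$. This map is bijective on $\pi_0$, and on $\pi_1$ it is given by the reduction $\breve A^\times\to k^\times$. We obtain an exact sequence
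$$\pi_0\spp^{h\GG}\to H^2(\GG,\breve U)\to\Br(\scc)\to\pi_{-1}\spp^{h\GG}\to H^3(\GG,\breve U).$$
The groups $\pi_i\spp^{h\GG}$ are torsion of order prime to $p$, and the groups $H^i(\GG,\breve U)$ are $\Z_p$-modules. So the two outer maps vanish and the remaining extension splits. By Section \ref{big}, Corollary \ref{propart} and Lemma \ref{finite}, we conclude that
$$\Br(\Sp_{K(n)})\simeq\Z_p^2\oplus\Z/2(p^n-1).\eqno\square$$

\begin{thebibliography}{BSSW2}
\bibitem[AMMN]{AMMN} B.~Antieau, A.~Mathew, M.~Morrow, T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).
\bibitem[BRS]{BRS} A.~Baker, B.~Richter, M.~Szymik, \emph{Brauer groups for commutative $S$-algebras}, J. Pure Appl. Algebra 216 (2012).
\bibitem[BSSW1]{BSSW1} T.~Barthel, T.~Schlank, N.~Stapleton, J.~Weinstein, \emph{On the rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.
\bibitem[BSSW2]{BSSW2} T.~Barthel, T.~Schlank, N.~Stapleton, J.~Weinstein, \emph{On Hopkins' Picard group}, arXiv preprint (2024).
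\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).
\bibitem[CSY]{CSY} S.~Carmeli, T.~Schlank, L.~Yanovski, \emph{Ambidexterity and height}, Adv. Math. 385 (2021).
\bibitem[\v CK]{CK} K.~\v Cesnavi\v cius, T.~Koshikawa, \emph{The $A_{\rm inf}$-cohomology in the semistable case}, Compos. Math. 155 (2019).
\bibitem[CDN1]{CDN1} P.~Colmez, G.~Dospinescu, W.~Nizio{\l}, \emph{Cohomology of $p$-adic Stein spaces}, Invent. Math. 219 (2020).
\bibitem[CDN2]{CDN2} P.~Colmez, G.~Dospinescu, W.~Nizio{\l}, \emph{Integral $p$-adic \'etale cohomology of Drinfeld symmetric spaces}, Duke Math. J. 170 (2021).
\bibitem[DH]{DH} E.~Devinatz, M.~Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004).
\bibitem[DN]{DN} G.~Dospinescu, W.~Nizio{\l}, \emph{On de Rham flip-flopping in dual towers}, arXiv:2603.07869.
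\bibitem[Ef]{Ef} A.~Efimov, \emph{K-theory and localizing invariants of large categories}, arXiv:2405.12169.
\bibitem[GL]{GL} D.~Gepner, T.~Lawson, \emph{Brauer groups and Galois cohomology of commutative ring spectra}, Compos. Math. 157 (2021).
\bibitem[GK]{GK} E.~Grosse-Kl\"onne, \emph{Integral structures in the $p$-adic holomorphic discrete series}, Represent. Theory 9 (2005).
\bibitem[HL]{HL} M.~Hopkins, J.~Lurie, \emph{On Brauer groups of Lubin-Tate spectra I}, preprint (2017).
\bibitem[HMS]{HMS} M.~Hopkins, M.~Mahowald, H.~Sadofsky, \emph{Constructions of elements in Picard groups}, Contemp. Math. 158 (1994).
\bibitem[HS]{HS} M.~Hovey, N.~Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999), no.~666.
\bibitem[Ka]{Kato} K.~Kato, \emph{On $p$-adic vanishing cycles (application of ideas of Fontaine-Messing)}, Adv. Stud. Pure Math. 10 (1987).
\bibitem[La]{Laz} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).
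\bibitem[Ma]{Mat} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016).
\bibitem[Mo1]{Mor1} I.~Mor, \emph{Picard and Brauer groups of $K(n)$-local spectra via profinite Galois descent}, arXiv preprint (2023).
\bibitem[Mo2]{Mor2} I.~Mor, \emph{The relative Brauer group of $K(1)$-local spectra}, arXiv preprint (2023).
\bibitem[Ro]{Rog} J.~Rognes, \emph{Galois extensions of structured ring spectra}, Mem. Amer. Math. Soc. 192 (2008), no.~898.
\bibitem[SS]{SS} P.~Schneider, U.~Stuhler, \emph{The cohomology of $p$-adic symmetric spaces}, Invent. Math. 105 (1991).
\bibitem[SW]{SW} P.~Scholze, J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).
\bibitem[St]{Str} N.~Strickland, \emph{Products on $MU$-modules}, Trans. Amer. Math. Soc. 351 (1999).
\bibitem[Ta]{Ta} J.~Tate, \emph{$p$-divisible groups}, in: Proceedings of a Conference on Local Fields, Springer, 1967.
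\end{thebibliography}

\end{document}
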